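\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\ddc}{dd^c}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lel}{\operatorname{lel}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Exponential mixing for all polynomial-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a polynomial-like map of topological degree at least $2,$ in any
dimension. We show that its equilibrium measure is exponentially mixing,
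hyperbolic, and the only measure of maximal entropy. This removes the hypothesis
of large topological degree from the theory of Dinh and Sibony. We also prove
that this hypothesis holds exactly when the filled Julia set lies in no proper
analytic set, and that it holds for a dense set of maps.
\end{abstract}

\section{Introduction}

Let $V$ be a bounded convex open subset of $\C^k$ and let $U\Subset V$ be open.
A proper holomorphic map $f\colon U\to V$ is called \textit{polynomial-like}. It
is a ramified covering, and we always assume that its \textit{topological degree}
$d$ is at least $2.$ The open sets $U_n:=f^{-n}(V)$ decrease to a compact set
$K,$ the \textit{filled Julia set}. For $k=1,$ the study of these maps reduces to
that of polynomials \cite{DH}. No such reduction is available for $k\geq2,$ where
the class contains the lifts of the endomorphisms of $\mathbb P^{k-1}$ together
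with their transcendental perturbations. General references are \cite{DS03} and
\cite[Chapter 2]{DS10}.

Dinh and Sibony \cite{DS03} proved that if $\rho$ is a probability measure on $V$
without mass on pluripolar sets, then $d^{-n}(f^n)^*\rho$ converges to a measure
$\mu$ independent of $\rho,$ the \textit{equilibrium measure}. Its support
$J\subset K$ is the \textit{Julia set}. The measure $\mu$ is invariant and mixing,
it satisfies $f^*\mu=d\mu,$ and it integrates $\log|\Jac f|.$ Its entropy $\log d$
is equal to the topological entropy of $f$ on $K.$

The finer properties of $\mu$ depend on the growth of volumes. Fix a convex open
set $W$ with $U\Subset W\Subset V$ and set $\omega:=\ddc|z|^2.$ For
$0\leq p\leq k,$ there are two \textit{dynamical degrees}
$$d_p:=\limsup_{n\to\infty}\|(f^n)_*\omega^{k-p}\|_W^{1/n},\qquad
d_p^*:=\limsup_{n\to\infty}\sup_S\|(f^n)_*S\|_W^{1/n},$$
where $\|\cdot\|_W$ is the mass on $W$ and $S$ runs over the positive closed
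currents of bidimension $(p,p)$ and mass $1$ on $W.$ They do not change if $W$ is
replaced by another relatively compact neighborhood of $K.$ Bianchi, Dinh and
Rakhimov \cite[Theorem 1.3]{BDR} showed that
\begin{equation}\label{eq bdr}
d_0\leq\cdots\leq d_{k-1}\leq d_k=d\qquad\text{and}\qquad
d^*_0\leq\cdots\leq d^*_{k-1}\leq d^*_k=d.
\end{equation}

One says that $f$ has \textit{large topological degree} if $d_{k-1}^*<d.$ This
condition is open, and it holds if and only if all plurisubharmonic (p.s.h.)
functions on $V$ are $\mu$-integrable. It implies that $\mu$ is exponentially
mixing and hyperbolic \cite{DS03,DS10}, and it is the standing hypothesis in later
work on entropy and stability, see e.g. \cite{Bi,BBR,BJX}. It is not always
satisfied: for $(z,w)\mapsto(2z,w^2),$ the line $\{z=0\}$ contains $K$ and
$d_1^*=d.$ The questions of hyperbolicity and of uniqueness of the measure of
maximal entropy are raised in the introduction of \cite{DS03}. As far as we know,
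the literature does not settle them for general maps, gives no general rate of
mixing, and does not say whether $d_{k-1}=d$ can occur.

Our main result needs no hypothesis on $f.$ It concerns the transfer operator
$$\Lambda\varphi(x):=\frac1d\sum_{y\in f^{-1}(x)}\varphi(y),$$
where the preimages are counted with multiplicity.

\begin{theorem}\label{th main}
Every polynomial-like map satisfies $d_{k-1}<d.$ Moreover, one can find
$0<\lambda<1$ and constants $C_\alpha,$ $0<\alpha\leq2,$ such that
\begin{equation}\label{eq main}
\|\Lambda^n\varphi-\la\mu,\varphi\ra\|_{L^1(\mu)}+
\|\Lambda^n\varphi-\la\mu,\varphi\ra\|_{L^1(W)}
\leq C_\alpha\lambda^{n\alpha/2}\|\varphi\|_{\mathcal C^\alpha}
\end{equation}
for all $n\geq0$ and $\varphi\in\mathcal C^\alpha(V).$ Hence $\mu$ is
exponentially mixing: if $\psi\in L^\infty(\mu),$ then
$$|\la\mu,\varphi\,(\psi\circ f^n)\ra-\la\mu,\varphi\ra\la\mu,\psi\ra|\leq
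C_\alpha\lambda^{n\alpha/2}\|\varphi\|_{\mathcal C^\alpha}\|\psi\|_\infty.$$
\end{theorem}

The proof rests on a structure theorem, which says that an analytic set containing
$K,$ as in the example above, is the only obstruction to large topological degree.

\begin{theorem}\label{th struct}
Let $X$ be the smallest analytic subset of $V$ containing $J.$ Then $X$ has pure
dimension and contains $K.$ If $v$ is p.s.h. on $V$ and is not identically
$-\infty$ on any irreducible component of $X,$ then $e^{-\epsilon v}$ is
$\mu$-integrable for some $\epsilon>0.$ In particular, the following are
equivalent:
\begin{itemize}
\item[(i)] $f$ has large topological degree;
\item[(ii)] $K$ is not pluripolar;
\item[(iii)] $K$ is contained in no proper analytic subset of $V.$
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor dense}
Maps of large topological degree are dense. More precisely, for all affine maps
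$a$ close to the identity and outside a pluripolar set, the map
$a^{-1}\circ f\colon f^{-1}(a(W))\to W$ has large topological degree.
\end{corollary}

The method comes from Taflin's work on attracting sets in $\mathbb P^k$ \cite{Ta}.
There, Harnack's inequality along structural discs converts the strict inclusion
of a trapping region into a contraction on $\ddc$-closed forms. General forms are
reached by splitting the time as $n=i+l,$ under an assumption on the differential
of the map. A contraction on pluriharmonic functions was already known for
polynomial-like maps \cite{DS03}.

We apply Harnack's inequality to the whole cone of p.s.h. functions on $X.$ It
shows that if $\Lambda$ does not contract this cone, then some function is pushed
to $-\infty$ at a linear rate. We exclude this with the theorems of Skoda and Siu,
as in the study of Green currents in \cite{FJ,Gu}. This step replaces the
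assumption on the differential. A second use of Harnack's inequality shows that
$X$ attracts all backward orbits exponentially fast. The two estimates are
combined by Taflin's splitting, with the translates of $X$ in the role of
structural discs.

With the volume estimates of Gromov \cite{Gr} and Briend--Duval \cite{BD}, see
also \cite{BBR}, the inequality $d_{k-1}<d$ leads to our last result.

\begin{theorem}\label{th hyp}
For every polynomial-like map, $\mu$ is the unique measure of maximal entropy, and
its Lyapunov exponents are at least $\frac12\log(d/d_{k-1})>0.$
\end{theorem}

\section{Harnack's inequality and preimages}\label{sec harnack}

We first list some classical properties of p.s.h. functions on a connected complex
manifold $Y,$ see \cite{De,Ho}. The Lelong number $\lel(v,x)$ is normalized by
$\lel(\log|z|,0)=1.$
\begin{itemize}
\item A sequence of p.s.h. functions $v_n\leq0$ either tends to $-\infty$ locally
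uniformly, or has a subsequence converging in $L^1_{loc}$ to a p.s.h. function
$v.$ Along this subsequence, $\limsup v_n(x_n)\leq v(x)$ if $x_n\to x,$ and
$\limsup\lel(v_n,x)\leq\lel(v,x).$
\item (Skoda) If $\lel(v,x)<1,$ then $e^{-v}$ is integrable near $x.$ So, on a
given compact set, $e^{-\gamma v}$ is integrable for small $\gamma>0.$
\item (Siu) For $\epsilon>0,$ the set $\{\lel(v,\cdot)\geq\epsilon\}$ is a proper
analytic subset of $Y.$
\end{itemize}
We use Harnack's inequality in the following form.

\begin{lemma}\label{le harnack}
Let $E\Subset Y$ and let $m$ be a probability measure on $Y$ with compact support
and bounded density. There is $c>0$ such that $\sup_Ev\leq c\la m,v\ra$ for every
p.s.h. function $v\leq0$ on $Y.$
\end{lemma}
\begin{proof}
Otherwise, there are $v_n\leq0$ with $\la m,v_n\ra=-1$ and $\sup_Ev_n\to0.$ A
limit value $v$ satisfies $\la m,v\ra=-1$ and vanishes at a point of
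$\overline E.$ This contradicts the maximum principle.
\end{proof}

From now on, $\rho$ is the normalized Lebesgue measure on $W$ and
$\rho_n:=d^{-n}(f^n)^*\rho.$ The symbol $\lesssim$ denotes an inequality up to a
constant which does not depend on the number of iterations. If $v$ is p.s.h. on
$V,$ then $\Lambda v$ is p.s.h. on $V$ and is at most $\sup_Uv.$ Hence, when $v$
is bounded from above, Lemma \ref{le harnack} gives
\begin{equation}\label{eq harnack}
c\big(\sup\nolimits_Vv-\la\rho,v\ra\big)\leq\sup\nolimits_Vv-\sup\nolimits_Uv\leq
\sup\nolimits_Vv-\sup\nolimits_V\Lambda v.
\end{equation}
Let $v$ be p.s.h. on $U$ and $\mu$-integrable. Since
$\sup_V\Lambda^nv\geq\la\mu,\Lambda^nv\ra=\la\mu,v\ra,$ we can sum these
inequalities and obtain
\begin{equation}\label{eq sum}
\sum_{n\geq2}\big\|\sup\nolimits_V\Lambda^nv-\Lambda^nv\big\|_{L^1(\rho)}<\infty.
\end{equation}

Set $u:=\log|\Jac f|$ and $\mu_n^x:=d^{-n}(f^n)^*\delta_x.$ Let $\Crit$ be the
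critical set and let $P:=\bigcup_{n\geq1}f^n(\Crit\cap U_n).$ As $u$ is
$\mu$-integrable and $f^*\mu=d\mu,$ we have $\mu(P)=0$ and $f^{-1}(J)=J.$ The
second assertion below is deduced from the first by the usual construction of
inverse branches \cite{BD,DS03}.

\begin{proposition}\label{prop equi}
The series $\sum_{n\geq1}\|\ddc\Lambda^nu\|_U$ converges. For every
$x\in V\setminus P,$ the measures $\mu_n^x$ converge to $\mu.$
\end{proposition}
\begin{proof}
The first assertion follows from \eqref{eq sum} for $v=u,$ since $U\Subset W.$ For
the second one, we can replace $x$ by its preimages and assume that $x\in U.$ It
suffices to test against a smooth bounded p.s.h. function $\varphi.$ By
\eqref{eq sum} and the convergence $\rho_n\to\mu,$ the sequence $\Lambda^n\varphi$
tends to $\la\mu,\varphi\ra$ almost everywhere on $W.$ So it does almost
everywhere near $x$ on almost every complex line through $x.$

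We have $\Lambda^nu=d^{-n}\log|\Delta_n|,$ where
$\Delta_n(z):=\prod_{y\in f^{-n}(z)}\Jac f(y)$ is holomorphic and
$\Delta_n(x)\neq0.$ By Crofton's formula and the first assertion, on almost every
line through $x$ the zeros of all the $\Delta_n,$ weighted by $d^{-n},$ form a
finite measure near $x.$ It has no atom at $x.$ Fix a line with both properties
and $\epsilon>0.$ On a small disc $D$ of this line centered at $x,$ the numbers
$z_n$ of zeros of $\Delta_n,$ counted with multiplicity, satisfy
$\sum d^{-n}z_n<\epsilon.$

An inverse branch $g$ of $f^{n-1}$ on $D$ whose image avoids $f(\Crit)$ yields $d$
inverse branches of $f^n.$ For each of the other branches, the factor
$\Delta_1\circ g$ of $\Delta_n$ vanishes somewhere on $D,$ so there are at most
$z_n$ of them. By induction, $f^n$ has at least $(1-d\epsilon)d^n$ inverse
branches on $D$ with disjoint graphs. They are uniformly bounded, hence
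equicontinuous. Comparing $x$ with nearby points of $D$ where the convergence
holds, we get
$\limsup|\Lambda^n\varphi(x)-\la\mu,\varphi\ra|\leq2d\epsilon\|\varphi\|_\infty.$
\end{proof}

\section{Zariski closure of the Julia set}\label{sec zariski}

In this section we show that $\Lambda$ contracts the p.s.h. functions on the set
$X$ of Theorem \ref{th struct}. By compactness of $J$ and minimality of $X,$ this
set has finitely many irreducible components $X_j,$ and each of them contains a
point of $J$ lying in no other component. In particular, the open subset
$X_j\setminus\bigcup_{i\neq j}X_i$ of $X$ has positive $\mu$-measure.

\begin{lemma}\label{le pure}
We have $f^{-1}(X)\subset X,$ and $X$ has pure dimension $\ell\geq1.$
\end{lemma}
\begin{proof}
Let $h$ be a holomorphic function on $V$ vanishing on $X.$ The holomorphic
functions $\Lambda(h^j),$ $j\geq1,$ vanish on $J,$ thus on $X.$ By Newton's
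identities, $h$ vanishes on $f^{-1}(X).$ As $V$ is Stein, $f^{-1}(X)\subset X.$

Let $X'$ be the union of the components of maximal dimension $\ell.$ The set
$f^{-1}(X')\subset X$ has pure dimension $\ell,$ so it is contained in $X'.$ Since
$\mu(X')>0,$ ergodicity gives $\mu(X')=1,$ and $X'=X.$ Finally $\ell\geq1,$
because a point of $J\setminus P$ has $d^n$ distinct preimages under $f^n.$
\end{proof}

Fix a resolution of singularities $\pi\colon\widetilde X\to X.$ The connected
components of $\widetilde X$ correspond to the $X_j.$ Let $\PSH(X)$ be the set of
p.s.h. functions on $\widetilde X$ which are not identically $-\infty$ on any
component. We identify them with functions on the regular part of $X.$ Lelong
numbers and $L^1_{loc}$ limits are always taken on $\widetilde X.$

The analytic set $\Sigma:=X\cap\big(\Sing X\cup f(U\cap\Sing X)\cup f(\Crit)\big)$
is nowhere dense in $X,$ since $\mu(X_j)>0=\mu(P).$ Near a point
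$x\in X\setminus\Sigma,$ each inverse branch of $f$ maps $X$ biholomorphically
onto an open subset of its regular part. So if $v\in\PSH(X),$ then $\Lambda v$ is
p.s.h. on $X\setminus\Sigma$ and is at most $\sup_{X\cap U}v.$ It extends to an
element of $\PSH(X)$ which is bounded from above.

As $X_i\setminus\Sigma$ is connected, $q_{ij}:=\mu^x_1(X_j)$ does not depend on
$x\in X_i\setminus\Sigma.$ This defines a stochastic matrix $Q.$ The entries of
$Q^n$ are the numbers $\mu_n^x(X_j)$ for generic $x\in X_i.$ By Proposition
\ref{prop equi}, they are all positive for large $n.$ Therefore $Q^n$ converges
exponentially fast to a matrix whose rows are all equal to a probability vector
$(p_j),$ with $p_j>0$ and $\sum_ip_iq_{ij}=p_j.$

Let $m$ be the probability measure on $X\cap W$ which is proportional to
$\omega^\ell$ on each $X_j\cap W$ and gives it mass $p_j.$ Its lift to
$\widetilde X$ has compact support and bounded density. Set
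$m_n:=\int\mu_n^x\,dm(x),$ so that $\la m_n,v\ra=\la m,\Lambda^nv\ra.$ Since
$m(P)=0,$ Proposition \ref{prop equi} gives $m_n\to\mu.$ Since $Df$ is bounded on
$f^{-1}(\overline W),$ there is $A>1$ such that
\begin{equation}\label{eq density}
m_n\lesssim d^{-n}(f^n)^*\omega^\ell\ \text{ on }f^{-n}(X\cap W),
\qquad m_n\leq A^nm.
\end{equation}
The inequality $t\leq s+e^{t-s}$ with $s=n\log A$ then gives, for $v\in\PSH(X),$
$\gamma>0$ and any Borel set $E,$
\begin{equation}\label{eq young}
-\gamma\int_Ev\,dm_n\leq m_n(E)\,n\log A+\int_Ee^{-\gamma v}dm.
\end{equation}
With $E=X$ and $\gamma$ small, we see that $\la m_n,v\ra=O(n).$

If $v\in\PSH(X)$ is bounded from above, let $\overline v$ be the function equal to
$\sup_{X_j}v$ on each $X_j,$ and set
$$M(v):=\la m,\overline v\ra,\qquad N(v):=\la m,\overline v-v\ra,\qquad
\|v\|:=N(v)+\|\overline v\|_\infty.$$
We have $\sup_{X_i}\Lambda v\leq\sum_jq_{ij}\sup_{X_j\cap U}v.$ Averaging with the
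weights $p_i$ and applying Lemma \ref{le harnack} on each component of
$\widetilde X,$ we find $c>0$ such that $M(\Lambda v)\leq M(v)-cN(v).$ As
$M(\Lambda^nv)\geq\la m_n,v\ra,$ it follows that
\begin{equation}\label{eq drift}
c\sum_{i=0}^{n-1}N(\Lambda^iv)\leq M(v)-\la m_n,v\ra.
\end{equation}

\begin{lemma}\label{le nomass}
The measure $\mu$ has no mass on nowhere dense analytic subsets of $X.$
\end{lemma}
\begin{proof}
Let $Z$ be such a set and assume that $\mu(Z)>0.$ Choose a holomorphic function
$h$ on $V$ which vanishes on $Z$ but not identically on any $X_j.$ Set
$v_i:=\Lambda^i\log|h|\in\PSH(X)$ and
$$w_n:=\frac1n\sum_{i=1}^n(v_i-\overline v_i)\leq0.$$
Since $\la m_n,v_1\ra=O(n),$ \eqref{eq drift} shows that $\la m,w_n\ra$ is
bounded. So a subsequence of $(w_n)$ converges to some $w\in\PSH(X).$

Near a point $x\in X\setminus P,$ we have $v_i=d^{-i}\sum_g\log|h\circ g|,$ where
$g$ runs over the inverse branches of $f^i.$ Hence, at every point of
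$\pi^{-1}(x),$ the Lelong number of $w_n$ is at least
$n^{-1}\sum_{i=1}^n\Lambda^i\mathbf 1_Z(x).$ On $L^2(\mu),$ the operator $\Lambda$
is adjoint to the composition with $f.$ By the mean ergodic theorem, these
averages tend to $\mu(Z)$ in $L^2(\mu),$ thus almost everywhere along a further
subsequence. Therefore
$$Z':=\pi\big(\{\lel(w,\cdot)\geq\mu(Z)\}\big)$$
has full measure. By the theorems of Siu and Remmert, $Z'$ is an analytic subset
of $V$ of dimension less than $\ell.$ Being closed, it contains $J.$ This
contradicts the definition of $X.$
\end{proof}

\begin{lemma}\label{le sublinear}
For every $v\in\PSH(X),$ we have $\la m_n,v\ra=o(n).$
\end{lemma}
\begin{proof}
The sequence is bounded from above. Fix $\gamma>0$ with
$e^{-\gamma v}\in L^1(m)$ and let $\epsilon>0.$ By Siu's theorem and Lemma
\ref{le nomass}, the compact set
$\overline W\cap\pi(\{\lel(v,\cdot)\geq\epsilon\})$ has a closed neighborhood $E$
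with $\mu(E)<\epsilon.$ Then $m_n(E)<\epsilon$ for large $n.$ By Skoda's theorem,
$e^{-v/\epsilon}$ is $m$-integrable on $X\setminus E.$ We apply \eqref{eq young}
on $E$ with the exponent $\gamma,$ and on $X\setminus E$ with the exponent
$1/\epsilon.$ This gives
$$\limsup_{n\to\infty}-\frac1n\la m_n,v\ra\leq(\gamma^{-1}+1)\,\epsilon\log A,$$
and $\epsilon$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop gap}
There are $C>0$ and $0<\theta<1$ such that every $v\in\PSH(X)$ which is bounded
from above is $\mu$-integrable and satisfies
$$\|\Lambda^nv-\la\mu,v\ra\|\leq C\theta^n\|v\|.$$
\end{proposition}
\begin{proof}
The operator $\Lambda$ acts by the matrix $Q$ on the functions which are constant
on each $X_j,$ and adding such a function does not change $N.$ The function
$\Lambda(v-\overline v)$ is non-positive and, by \eqref{eq density}, its
$L^1(m)$-norm is at most $AN(v).$ Hence, uniformly in $v,$
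\begin{equation}\label{eq step}
N(\Lambda v)\leq\|\Lambda(v-\overline v)\|\lesssim N(v).
\end{equation}

We claim that there is $n_0$ such that $\min_{i\leq n_0}N(\Lambda^iv)\leq N(v)/2$
for all $v.$ If not, for each $n$ there is $v_n$ with $\overline v_n=0,$
$N(v_n)=1$ and $N(\Lambda^iv_n)>1/2$ for $i\leq n.$ By \eqref{eq drift},
$\la m_i,v_n\ra\leq-ci/2$ for $i\leq n.$ Since $\la m,v_n\ra=-1,$ a subsequence of
$(v_n)$ converges to some $v_\infty\in\PSH(X).$ Each $m_i$ has compact support and
bounded density, so $\la m_i,v_\infty\ra\leq-ci/2$ for all $i.$ This contradicts
Lemma \ref{le sublinear}.

The claim and \eqref{eq step} give $N(\Lambda^nv)\lesssim2^{-n/n_0}N(v).$ Again by
\eqref{eq step}, the vectors $a_n:=(\sup_{X_j}\Lambda^nv)_j$ satisfy
$a_{n+1}=Qa_n+O(N(\Lambda^nv)).$ The exponential convergence of $Q^n$ then gives a
real number $b$ with $\|\Lambda^nv-b\|\leq C\theta^n\|v\|,$ where $C$ and
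$\theta<1$ are independent of $v.$

It remains to identify $b.$ We extend $v$ to $X$ as an upper semicontinuous
function. By Lemma \ref{le nomass}, $\mu(\Sigma)=0,$ so
$\la\mu,v\ra=\la\mu,\Lambda^nv\ra\leq\sup_X\Lambda^nv,$ and $\la\mu,v\ra\leq b.$
Conversely, $m_n\to\mu$ implies that $b=\lim\la m_n,v\ra\leq\la\mu,v\ra.$
\end{proof}

\section{Mixing speed}\label{sec speed}

We now pass from $X$ to $V.$ In the next two lemmas we assume that $X\neq V.$ By
Cartan's theorem A, there is a holomorphic map $h\colon V\to\C^s,$ vanishing on
$X,$ whose components generate the ideal sheaf of $X$ near $\overline W.$

\begin{lemma}\label{le attract}
There is $0<\theta_1<1$ such that $\dist(y,X)\lesssim\theta_1^n$ uniformly for
$y\in U_n.$ In particular, $K\subset X.$ Moreover, $\|D(h\circ g)(x)\|$ is bounded
uniformly in $n\geq1,$ in $x\in(X\cap W)\setminus P$ and in the inverse branch $g$
of $f^n$ near $x.$
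\end{lemma}
\begin{proof}
For $n\geq1,$ the function $H_n(z):=\max_{y\in f^{-n}(z)}\log|h(y)|$ is p.s.h. on
$V.$ If $s_n:=\sup_{U_n}\log|h|,$ then $\sup_VH_n=s_n$ and $\sup_UH_n=s_{n+1}.$
Let $x$ be as in the statement. Near $x$ we have $H_n=\max_g\log|h\circ g|,$ and
$h(g(x))=0$ by Lemma \ref{le pure}. So $\lel(H_n,x)\geq1.$ With
$r:=\dist(W,\partial V),$ the Schwarz lemma gives
$$H_n(z)\leq s_n+\log(|z-x|/r)\quad\text{for }|z-x|<r.$$
This implies that $\|D(h\circ g)(x)\|\leq e^{s_1}/r.$ For one fixed
$x\in J\setminus P,$ it also shows that $s_n-\la\rho,H_n\ra$ is bounded from below
by a positive constant. By \eqref{eq harnack}, the same holds for $s_n-s_{n+1}.$
Thus $\sup_{U_n}|h|$ decays exponentially, and we conclude by the \L ojasiewicz
inequality.
\end{proof}

Next, we compare $X$ with its translates. The point is that only exponential
closeness is needed.

\begin{lemma}\label{le translate}
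There is $B>2$ such that, uniformly in $\varphi\in\mathcal C^1(V),$ $i\geq1$ and
$t\in\C^k$ with $|t|\leq B^{-i},$
$$\int|\Lambda^i\varphi(x+t)-\Lambda^i\varphi(x)|\,dm(x)\lesssim
2^{-i}\|\varphi\|_{\mathcal C^1}.$$
\end{lemma}
\begin{proof}
We first bound $\Jac f^i$ from below. For $m_i$-almost every $y,$ the points $y$
and $x:=f^i(y)$ are regular points of $X\cap W,$ we have $x\notin P,$ and
$Df^i(y)$ maps $T_yX$ onto $T_xX.$ Thus $|\Jac f^i(y)|=J_T(y)J_\perp(y),$ where
$J_T$ and $J_\perp$ are the moduli of the determinants of the maps induced on the
tangent and normal spaces. By \eqref{eq density},
$$m_i\{J_T\leq1\}\lesssim d^{-i}\leq2^{-i}.$$
Set $\Xi:=\|\wedge^{k-\ell}Dh\|.$ The kernel of $Dh(y)$ is $T_yX.$ So if $g$ is
the inverse branch of $f^i$ with $g(x)=y,$ then
$$\|\wedge^{k-\ell}D(h\circ g)(x)\|=\Xi(y)/J_\perp(y).$$
By Lemma \ref{le attract}, $J_\perp\gtrsim\Xi.$ As $\log\Xi\in\PSH(X),$ the
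function $\Xi^{-\gamma}$ is $m$-integrable for some $\gamma>0.$ Hence
$m_i\{\Xi\leq b^{-i}\}\lesssim A^ib^{-\gamma i}\leq2^{-i}$ for a large constant
$b.$ Altogether, $|\Jac f^i|\gtrsim b^{-i}$ on $f^{-i}(X\cap W)$ outside a set
$E_i$ with $m_i(E_i)\lesssim2^{-i}.$

The map $f$ is Lipschitz near $f^{-1}(\overline W).$ So there is $b'>1$ such that
$f^i$ is defined on the ball of radius $b'^{-i}$ around any $y\in f^{-i}(W).$ It
takes values in $V.$ By Cauchy's estimates, its first and second derivatives on
the ball of half this radius are at most exponential in $i.$ If moreover
$y\in f^{-i}(X\cap W)\setminus E_i,$ then the norm of $Df^i(y)^{-1}$ is also at
most exponential in $i.$ The inverse function theorem then gives a constant $B$
such that $g$ extends to the ball of center $x$ and radius $(2/B)^i.$ Since $g$
takes values in $U,$ the Schwarz lemma yields $|g(x+t)-g(x)|\lesssim2^{-i}$ for
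$|t|\leq B^{-i}.$

Two inverse branches which differ at $x$ differ at every point of this ball. We
can therefore match the preimages of $x$ outside $E_i$ with distinct preimages of
$x+t,$ and
$$|\Lambda^i\varphi(x+t)-\Lambda^i\varphi(x)|\lesssim
\big(2^{-i}+\mu_i^x(E_i)\big)\|\varphi\|_{\mathcal C^1}.$$
It suffices to integrate with respect to $m.$
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th main}]
Consider first a p.s.h. function $\varphi$ with $\|\varphi\|_{\mathcal C^2}\leq1$
and $\la\mu,\varphi\ra=0.$ All the constants below are independent of $\varphi.$
By Proposition \ref{prop gap},
\begin{equation}\label{eq onX}
\Lambda^i\varphi\lesssim\theta^i\quad\text{on }X.
\end{equation}
We claim that $\sup_V\Lambda^n\varphi\lesssim\lambda^n$ for some $\lambda<1.$ We
can assume that $X\neq V.$

Fix an integer $q$ with $\theta_1^q<1/B,$ and let $l:=qi$ with $i$ large. By Lemma
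\ref{le attract}, every $y\in U_l$ can be written as $y=x+t$ with $x\in X\cap U$
and $|t|\leq B^{-i}.$ The function $\psi:=\max(\Lambda^i\varphi(\cdot+t),0)$ is
continuous and p.s.h. on $W.$ The mean value inequality on the analytic set $X,$
in the ball of center $x$ and radius $\dist(U,\partial W),$ gives
$\psi(x)\lesssim\la m,\psi\ra.$ By \eqref{eq onX} and Lemma \ref{le translate}, we
get $\Lambda^i\varphi(y)\lesssim\theta^i+2^{-i}.$ Therefore
$$\sup\nolimits_V\Lambda^{i+l}\varphi\leq\sup\nolimits_{U_l}\Lambda^i\varphi
\lesssim\theta^i+2^{-i}.$$
As $\sup_V\Lambda^n\varphi$ is non-increasing in $n,$ the claim holds with
$\lambda:=\max(\theta,1/2)^{1/(q+1)}.$

Since $\la\mu,\Lambda^n\varphi\ra=0,$ the claim gives
$\|\Lambda^n\varphi\|_{L^1(\mu)}\lesssim\lambda^n.$ For the same reason
$\sup_U\Lambda^n\varphi\geq0,$ so the first inequality in \eqref{eq harnack} gives
$\|\Lambda^n\varphi\|_{L^1(\rho)}\lesssim\lambda^n.$

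A real $\mathcal C^2$ function is the difference of two p.s.h. functions with
comparable $\mathcal C^2$ norms. So \eqref{eq main} holds for $\alpha=2.$ Its left
hand side is also bounded by a multiple of $\|\varphi\|_\infty,$ and the other
values of $\alpha$ follow by interpolation. Finally,
$d^{-n}(f^n)_*\omega=\ddc\Lambda^n|z|^2$ has mass $O(\lambda^n)$ on $U,$ so that
$d_{k-1}\leq\lambda d.$ The mixing estimate follows from
$\la\mu,\varphi\,(\psi\circ f^n)\ra=\la\mu,(\Lambda^n\varphi)\,\psi\ra.$
\end{proof}

\begin{remark}
The integer $n_0$ in Proposition \ref{prop gap} is obtained by compactness, so the
proof gives no explicit value for $\lambda.$ The map $(2z,w^2)$ shows that
$d_{k-1}$ cannot be replaced by $d^*_{k-1}$ in Theorem \ref{th main}.
\end{remark}

\section{Large topological degree}

\begin{proof}[Proof of Theorem \ref{th struct}]
The assertions on $X$ are contained in Lemmas \ref{le pure} and \ref{le attract}.
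Let $v$ be as in the statement, normalized by $v\leq0$ on $U.$ Then
$v\geq d\,(\Lambda v)\circ f$ on $U.$ So we can replace $v$ by $\Lambda v$ and
assume that $v\leq0$ on $V.$ For $t>0,$ set $v^t:=\max(v,-t).$ The quantities
$\|v^t\|$ are bounded in $t.$ By Proposition \ref{prop gap}, \eqref{eq density}
and Skoda's theorem, there is $\gamma>0$ such that, for all $n$ and $t,$
$$\mu\{v<-t-1\}\leq\la\mu,v^t-v\ra\lesssim\theta^n+\la m_n,v^t-v\ra\lesssim
\theta^n+A^ne^{-\gamma t}.$$
If $n$ is the integer part of $\gamma t/(2\log A),$ the last expression is
exponentially small in $t.$ Hence $e^{-\epsilon v}\in L^1(\mu)$ for small
$\epsilon>0.$

If (iii) holds, then $X=V$ because $K\subset X.$ So all p.s.h. functions are
$\mu$-integrable, which is equivalent to (i). This integrability implies (ii), and
(ii) implies (iii).
\end{proof}

\begin{remark}
Let $f(z,w)=(\beta z-w,w^2)$ with $|\beta|>1,$ on a suitable bidisc. Then $K$ and
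$J$ are the graphs of $\sum_{j\geq0}\beta^{-j-1}w^{2^j}$ over the closed unit disc
and over the unit circle. By Hadamard's gap theorem, this series extends across no
point of the circle, so (iii) holds. Thus $f$ has large topological degree, and the
graph of this Weierstrass function over the circle is not pluripolar.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor dense}]
Let $\mathcal A$ be the set of invertible affine maps $a$ with
$a(\overline W)\subset V.$ It is the complement of a hypersurface in a convex open
set, so it is connected. For $a\in\mathcal A,$ the map $f_a:=a^{-1}\circ f$ is
polynomial-like over $W.$ Its filled Julia set $K_a$ is the decreasing
intersection of the compact sets $K_{a,n}:=(f^{-1}\circ a)^n(\overline W).$

Let $\Phi$ be a polynomial on $(\C^k)^s.$ The maximum of
$\log|\Phi(y_1,\ldots,y_s)|$ over $y_j\in(f^{-1}\circ a)^n(x_j)$ is p.s.h. in
$(a,x_1,\ldots,x_s)$ and has a continuous exponential. Hence the maximum of
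$\log|\Phi|$ on $(K_{a,n})^s$ is p.s.h. in $a,$ and its decreasing limit, the
maximum on $(K_a)^s,$ is p.s.h. or identically $-\infty.$ We apply this to the
Vandermonde determinants defining the transfinite diameter $\tau(K_a)$ \cite{Za}.
It shows that $\log\tau(K_a)$ is a pointwise limit of such functions, uniformly
bounded from above. Since negligible sets are pluripolar \cite{BT}, $\tau(K_a)$
vanishes either everywhere or only on a pluripolar set. A compact set is
pluripolar if and only if its transfinite diameter is zero \cite{LT}. So, by
Theorem \ref{th struct}, it suffices to find one $a\in\mathcal A$ such that $f_a$
satisfies (iii).

Choose a regular value $b$ of $f$ and two of its preimages. After a translation,
they are $0$ and $y\neq0.$ Let $g$ be the inverse branch with $g(b)=0.$ Take a
basis in which no coordinate of $y$ vanishes. Let $\Theta$ be diagonal in this
basis, with multiplicatively independent eigenvalues of modulus $1.$ For small
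$\epsilon>0,$ set
$$a(x):=b+\epsilon\,Dg(b)^{-1}\Theta x,\qquad G:=g\circ a.$$
Then $f_a(y)=f_a(0)=0$ and $f_a\circ G$ is the identity of $W.$ So $G^n(y)\in K_a$
for all $n.$ We have $G(x)=\epsilon\Theta x+O(\epsilon^2|x|^2)$ on $W.$ Hence the
successive differences of the sequence $(\epsilon\Theta)^{-n}G^n$ are
$O(\epsilon(4\epsilon)^n).$ Its limit $\Psi$ is tangent to the identity at $0$ and
satisfies $\Psi\circ G=\epsilon\Theta\Psi.$ Moreover, no coordinate of
$\zeta:=\Psi(y)=y+O(\epsilon)$ vanishes.

Suppose that a non-zero holomorphic function $H$ on $W$ vanishes on $K_a.$ The germ
$H\circ\Psi^{-1}$ at $0$ vanishes at $\epsilon^n\Theta^n\zeta$ for large $n.$ So
its homogeneous part $H_0$ of lowest degree satisfies $H_0(\Theta^n\zeta)\to0.$ By
Kronecker's theorem, $H_0$ vanishes on the torus $\{|z_j|=|\zeta_j|\},$ hence
identically. This is a contradiction.
\end{proof}

\section{Hyperbolicity and maximal entropy}

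This section contains the proof of Theorem \ref{th hyp}. Let
$\chi_1\geq\cdots\geq\chi_k$ be the Lyapunov exponents of $\mu.$ Their sum is
$\la\mu,u\ra.$ The lower bound for $\chi_k$ appears in \cite{DS03} under the
assumption that the series of Proposition \ref{prop equi} converges, and we
include a short argument.

By \eqref{eq sum} and the upper semicontinuity of $u,$ we have
$\lim\sup_V\Lambda^nu=\lim\la\rho_n,u\ra\leq\la\mu,u\ra.$ Consider the p.s.h.
function
$$w_n:=\Lambda^n\log\|\wedge^{k-1}Df^n\|=\sum_{i=1}^n\Lambda^iu+
\Lambda^n\log\|(Df^n)^{-1}\|.$$
The integral of $\Lambda^n\|(Df^n)^{-1}\|^2$ on $W$ is at most a constant times
$d^{-n}\|(f^n)_*\omega\|_W.$ The mean value inequality on balls of a fixed radius
and the concavity of the logarithm give
$$w_n\leq n\la\mu,u\ra+\frac n2\log(d_{k-1}/d)+o(n)\quad\text{uniformly on }J.$$
Since $\la\mu,w_n\ra/n\to\chi_1+\cdots+\chi_{k-1},$ we obtain
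$\chi_k\geq\frac12\log(d/d_{k-1}).$ This is positive by Theorem \ref{th main}.

For the uniqueness, it is enough to show that an ergodic measure $\nu\neq\mu$ on
$K$ has entropy less than $\log d.$ We write $S_n\psi:=\sum_{i<n}\psi\circ f^i$ and
fix $L>0$ with $\|Df\|\leq e^L$ on $f^{-1}(\overline W).$

\begin{lemma}\label{le deviation}
There are a continuous function $\psi$ on $U,$ bounded from above, and numbers
$b<\la\nu,\psi\ra$ and $\kappa>0$ such that
$\rho_n\{S_n\psi\geq nb\}\lesssim e^{-\kappa n}.$
\end{lemma}
\begin{proof}
Assume first that $f^*\nu\neq d\nu.$ There is a bounded continuous function
$\varphi$ on $V$ such that $\psi:=\varphi-(\Lambda\varphi)\circ f$ has positive
$\nu$-integral. With respect to $\rho_n,$ the functions
$\psi\circ f^{n-1},\ldots,\psi\circ f,\psi$ are bounded martingale differences.
Azuma's inequality gives the result with $b:=\la\nu,\psi\ra/2.$

Assume now that $f^*\nu=d\nu,$ so that $\nu=\int\mu_n^x\,d\nu(x)$ for all $n.$ As
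$\nu\neq\mu,$ Proposition \ref{prop equi} implies that $\nu(P)>0.$ The same
identity then gives $\nu(\Crit)>0.$ So $\psi:=\min(-u,T)$ has positive
$\nu$-integral for large $T,$ and we take $b:=0.$ Where $S_n\psi\geq0,$ we have
$|\Jac f^n|\leq1,$ and the density of $\rho_n$ is $O(d^{-n}).$
\end{proof}

\begin{lemma}\label{le mixed}
There is $0<\delta<\log d$ such that, for all $0\leq n_1\leq\cdots\leq n_k,$
$$\int_{f^{-n_k}(W)}(f^{n_1})^*\omega\wedge\cdots\wedge(f^{n_k})^*\omega\lesssim
d^{n_k}e^{-\delta(n_k-n_1)}.$$
\end{lemma}
\begin{proof}
A change of variables by $f^{n_1}$ reduces the proof to the case $n_1=0,$ and we
can assume that $k\geq2.$ By Theorem \ref{th main}, there is $\beta>0$ with
$d_{k-1}<de^{-2\beta}.$ Let $R:=1+2kL/\beta$ and let $j<k$ be the largest index
with $n_{j+1}\geq Rn_j.$ It exists since $n_1=0,$ and we have $n_k\leq R^kn_{j+1}.$
The product of the first $j$ factors is at most
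$e^{2kLn_j}\omega^j\leq e^{\beta n_{j+1}}\omega^j.$ So the integral is at most
$e^{\beta n_{j+1}}\|T_k\|_W,$ where the positive closed currents $T_i$ are defined
by
$$T_{j+1}:=(f^{n_{j+1}})_*\omega^j,\qquad
T_{i+1}:=(f^{n_{i+1}-n_i})_*(T_i\wedge\omega)\quad\text{for }j<i<k.$$
By \eqref{eq bdr}, we have $\|T_{j+1}\|_W\lesssim(de^{-2\beta})^{n_{j+1}}$ and, for
any fixed $\epsilon>0,$
$\|T_{i+1}\|_W\lesssim(de^\epsilon)^{n_{i+1}-n_i}\|T_i\|_W.$ The integral is
therefore $O(d^{n_k}e^{-\beta n_{j+1}+\epsilon n_k}).$ It suffices to take
$\epsilon<\beta R^{-k}.$
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th hyp}]
With the notation of Lemma \ref{le deviation}, choose $b<b'<b''<\la\nu,\psi\ra.$
Let $G_n:=\{x\in U_n\,|\,S_n\psi(x)\geq nb'\}$ and
$$I_n:=\sum_{0\leq n_1,\ldots,n_k<n}\int_{G_n}
(f^{n_1})^*\omega\wedge\cdots\wedge(f^{n_k})^*\omega.$$
Let $n'$ be the integer part of $(1-\eta)n.$ We fix $0<\eta<1/2$ so small that
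$2kL\eta<\kappa/4$ and that $S_{n'}\psi\geq n'b$ on $G_n$ for large $n.$

If all the $n_j$ are at least $n',$ the integrand is at most
$e^{2kL(n-n')}(f^{n'})^*\omega^k.$ By Lemma \ref{le deviation}, the corresponding
term is $O(d^ne^{-\kappa n/4}).$ By Lemma \ref{le mixed}, each of the other terms
is $O(d^ne^{-\delta\eta n}).$ There are $n^k$ terms, so
\begin{equation}\label{eq volume}
\limsup_{n\to\infty}\frac1n\log I_n<\log d.
\end{equation}

Let $h_\nu$ be the entropy of $\nu,$ which we can assume positive, and let
$\epsilon>0.$ By the theorems of Birkhoff and Brin--Katok \cite{BK}, for $r>0$
small and $n$ large, there is an $(n,r)$-separated set $F_n\subset K$ with at least
$e^{n(h_\nu-\epsilon)}$ points, on which $S_n\psi\geq nb''.$ The graph
$$\Gamma_n:=\{(x,f(x),\ldots,f^{n-1}(x))\,|\,x\in U_n\}$$
is an analytic subset of dimension $k$ of the product $U^n.$ The balls of radius
$r/2$ centered at its points over $F_n$ are disjoint. If $r$ is small, they are
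contained in $U^n$ and meet $\Gamma_n$ only over $G_n.$ By Lelong's inequality, the
volume of $\Gamma_n$ in each of them is bounded from below independently of $n.$
Up to a constant factor, $I_n$ is the volume of $\Gamma_n$ over $G_n.$ Hence
$e^{n(h_\nu-\epsilon)}\lesssim I_n.$ Since $\epsilon$ is arbitrary,
\eqref{eq volume} gives $h_\nu<\log d.$
\end{proof}

\begin{thebibliography}{BDR24}

\bibitem[BBR24]{BBR} S. Bazarbaev, F. Bianchi and K. Rakhimov. On the support of
measures of large entropy for polynomial-like maps. arXiv:2409.02039.

\bibitem[BT82]{BT} E. Bedford and B. A. Taylor. A new capacity for
plurisubharmonic functions. \textit{Acta Math.} 149 (1982).

\bibitem[Bia19]{Bi} F. Bianchi. Misiurewicz parameters and dynamical stability of
polynomial-like maps of large topological degree. \textit{Math. Ann.} 373 (2019).

\bibitem[BDR24]{BDR} F. Bianchi, T.-C. Dinh and K. Rakhimov. Monotonicity of
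dynamical degrees for H\'enon-like and polynomial-like maps. \textit{Trans. Amer.
Math. Soc.} 377 (2024); arXiv:2307.10665.

\bibitem[BJX26]{BJX} F. Bianchi, Z. Ji and J. Xie. Equilibrium webs and stability
for arbitrary families of endomorphisms of projective spaces. arXiv:2611.06211.

\bibitem[BD01]{BD} J.-Y. Briend and J. Duval. Deux caract\'erisations de la mesure
d'\'equilibre d'un endomorphisme de $\mathbb P^k(\C).$ \textit{Publ. Math. IH\'ES}
93 (2001).

\bibitem[BK83]{BK} M. Brin and A. Katok. On local entropy. In \textit{Geometric
dynamics}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Dem12]{De} J.-P. Demailly. \textit{Complex analytic and differential
geometry}. Online book, 2012.

\bibitem[DS03]{DS03} T.-C. Dinh and N. Sibony. Dynamique des applications d'allure
polynomiale. \textit{J. Math. Pures Appl.} 82 (2003); arXiv:math/0211271.

\bibitem[DS10]{DS10} T.-C. Dinh and N. Sibony. Dynamics in several complex
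variables: endomorphisms of projective spaces and polynomial-like mappings. In
\textit{Holomorphic dynamical systems}, Lecture Notes in Math. 1998, Springer,
2010.

\bibitem[DH85]{DH} A. Douady and J. H. Hubbard. On the dynamics of polynomial-like
mappings. \textit{Ann. Sci. \'Ecole Norm. Sup.} 18 (1985).

\bibitem[FJ03]{FJ} C. Favre and M. Jonsson. Brolin's theorem for curves in two
complex dimensions. \textit{Ann. Inst. Fourier} 53 (2003).

\bibitem[Gro03]{Gr} M. Gromov. On the entropy of holomorphic maps.
\textit{Enseign. Math.} 49 (2003).

\bibitem[Gue03]{Gu} V. Guedj. Equidistribution towards the Green current.
\textit{Bull. Soc. Math. France} 131 (2003).

\bibitem[H\"or94]{Ho} L. H\"ormander. \textit{Notions of convexity}. Birkh\"auser,
1994.

\bibitem[LT84]{LT} N. Levenberg and B. A. Taylor. Comparison of capacities in
$\C^n.$ In \textit{Analyse complexe}, Lecture Notes in Math. 1094, Springer, 1984.

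\bibitem[Taf13]{Ta} J. Taflin. Speed of convergence towards attracting sets for
endomorphisms of $\mathbb P^k.$ \textit{Indiana Univ. Math. J.} 62 (2013).

\bibitem[Zah75]{Za} V. P. Zaharjuta. Transfinite diameter, Chebyshev constants and
capacity for compacta in $\C^n.$ \textit{Math. USSR Sb.} 25 (1975).

\end{thebibliography}

\end{document}
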